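\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{cite,url}
\usepackage{enumitem}
\usepackage[left=1in,right=1in,top=1in,bottom=1in,foot=0.5in]{geometry}
\usepackage{thm-restate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\cang}{\widetilde{\angle}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Boundary rigidity of CAT(0) polyhedral complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite CAT(0) complex with Euclidean cells of arbitrary shapes and dimensions is determined, among all compact CAT(0) spaces, by the geodesic distances between its boundary points. This determination is stable in the Gromov--Hausdorff sense, and the same results hold for CAT($-1$) complexes with hyperbolic cells. We also prove the polyhedral version of Michel's conjecture in every dimension: a uniquely geodesic polyhedral manifold is determined by its boundary distances among all polyhedral manifolds. The main proof peels the complex by decreasing distance to a basepoint and solves, at each step, a boundary rigidity problem in a link.
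\end{abstract}

\maketitle

\section{Introduction}

How much of a space can be recovered from the distances between the points of its boundary? For a tree, all of it, as was shown by Zareckii~\cite{Za} and Buneman~\cite{Bu}. Michel~\cite{Mi} conjectured the same answer for \emph{simple} Riemannian manifolds, which have strictly convex boundary and in which any two points are joined by a unique geodesic, depending smoothly on its ends. For surfaces, this was proved by Otal~\cite{Ot} and Croke~\cite{Cr} in negative and nonpositive curvature, and by Pestov and Uhlmann~\cite{PeUh} in general. In higher dimensions, important cases are due to Gromov~\cite{Gr}, Besson, Courtois, and Gallot~\cite{BeCoGa}, and Burago and Ivanov~\cite{BuIv}. Stefanov, Uhlmann, and Vasy~\cite{StUhVa} treated manifolds foliated by strictly convex hypersurfaces. These include the simple manifolds of nonpositive curvature, but not all simple manifolds~\cite{Am,La}; see~\cite{Yi} for the present state of the conjecture.

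For singular spaces, the problem has been studied one class of complexes at a time, with distances measured in the 1-skeleton. Haslegrave~\cite{Ha} solved it for nonpositively curved plane triangulations and quadrangulations. Haslegrave, Scott, Tamitegama, and Tan~\cite{HaScTaTa} treated CAT(0) cube complexes of dimension two and those embedded in $\R^3$, and Chalopin and Chepoi~\cite{ChCh} treated all finite CAT(0) cube complexes. Systolic and Helly complexes were then handled by Blufstein, Chalopin, and Chepoi~\cite{BlChCh}; see also~\cite{Bl,BlChCh2}. Each proof depends on the combinatorics of its class. This is unavoidable, since by an example of~\cite{Ha} graph distances do not determine even the plane CAT(0) complexes made of triangles and squares.

In this note, we measure distances as in Michel's problem, in the geodesic metric of the space. We prove that the CAT(0) condition alone then implies boundary rigidity, whatever the shapes of the cells and the branching of the complex. Moreover, the second space need not be a complex. The \emph{boundary} $\partial Y$ of a compact CAT(0) space $Y$ is the closure of the set of points beyond which some nonconstant geodesic cannot be prolonged. For a complex, this is the combinatorial boundary of~\cite{ChCh}. Boundaries always carry the restriction of the distance of the whole space.

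\begin{restatable}{theorem}{thmComplexes}\label{thm-complexes}
Let $X$ be a finite CAT(0) complex with Euclidean cells and let $Y$ be any compact CAT(0) space. Then every isometry $\partial X\to\partial Y$ extends to a unique isometry $X\to Y$. The same holds if $X$ has hyperbolic cells and both spaces are CAT($-1$).
\end{restatable}

Since $Y$ is arbitrary, the theorem implies its own stability. No bound on the dimension, the volume, or the number of cells of $Y$ is needed, and $Y$ may be a Riemannian manifold. For Euclidean regions and Riemannian competitors, stability in this sense was proved by Ivanov~\cite{Iv}.

\begin{restatable}{corollary}{corStability}\label{cor-stability}
Let $X$ be as in Theorem~\ref{thm-complexes}, and not a point. Let $Y_1,Y_2,\ldots$ be compact CAT(0) spaces (CAT($-1$) in the hyperbolic case). If $\partial Y_j$ converges to $\partial X$ in the Gromov--Hausdorff sense, then $Y_j$ converges to $X$.
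\end{restatable}

For manifolds, we can instead drop the curvature assumption on $Y$. A \emph{polyhedral manifold} is a finite connected Euclidean complex homeomorphic to a manifold with nonempty boundary. We call it \emph{simple} if any two of its points are joined by a unique shortest path. The next result is Michel's conjecture with polyhedral metrics in place of smooth ones. We do not settle the smooth conjecture.

\begin{restatable}{theorem}{thmManifolds}\label{thm-manifolds}
Let $X$ be a simple polyhedral manifold of any dimension and let $Y$ be any polyhedral manifold. Then every isometry $\partial X\to\partial Y$ extends to an isometry $X\to Y$.
\end{restatable}

To prove Theorem~\ref{thm-complexes}, we identify $X$ with $Y$ by decreasing distance to a basepoint, as in the corner peeling of~\cite{ChCh} and the layer stripping of~\cite{StUhVa}. Around a farthest point at which the identification could fail, $X$ is a cone. Since balls are strictly convex, the part already identified covers all of a small sphere around this point except a cap of angular radius \emph{less} than $\pi/2$. Identifying this cap is a boundary rigidity problem for a CAT(1) complex of smaller dimension, so we can use induction. Inductions through the links of a distance function were used by Adiprasito and Benedetti~\cite{AdBe} to collapse CAT(0) complexes, and a reduction to tangent cones was used by Ilmavirta, Lehtonen, and Salo~\cite{IlLeSa} for the X-ray transform of piecewise constant functions. To control the arbitrary space $Y$ we use the case of equality in the comparison inequality, as Bourdon~\cite{Bo} did for M\"obius embeddings of rank one symmetric spaces. The related problem of the marked length spectrum was studied for cone surfaces in~\cite{HePa,BaLe} and for Fuchsian buildings in~\cite{CoLa}.

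\section{Preliminaries}

This section fixes the notation. Our reference for standard facts is the book by Bridson and Haefliger~\cite{BrHa}.

\subsection{CAT($\kappa$) spaces}
Let $\kappa\in\{-1,0,1\}$ and let $M^2_\kappa$ be the hyperbolic plane, the Euclidean plane, or the unit sphere, respectively. Set $D=\pi$ if $\kappa=1$ and $D=\infty$ otherwise. A \emph{geodesic} is an isometric image of a segment. A metric space is \emph{CAT($\kappa$)} if points at distance less than $D$ are joined by a geodesic and geodesic triangles of perimeter less than $2D$ are at least as thin as their comparison triangles in $M^2_\kappa$. In such a space, the geodesic $[a,b]$ between points at distance less than $D$ is unique and depends continuously on $a$ and $b$, local geodesics of length at most $D$ are geodesics, and balls of radius less than $D/2$ are convex~\cite[II.1.4]{BrHa}.

We denote by $\cang_y(a,b)$ the angle at $y$ of the comparison triangle of $y,a,b$. It does not increase when $a$ and $b$ move towards $y$ along $[y,a]$ and $[y,b]$, and its limit is the \emph{angle} $\angle_y(a,b)$. The limit is the same if only $a$ tends to $y$. Equivalently, the derivative of $d(\cdot,b)$ at $y$ along $[y,a]$ is $-\cos\angle_y(a,b)$; this is the \emph{first variation formula}~\cite[II.3.5, II.3.6]{BrHa}. A \emph{direction} at $y$ is a class of nonconstant geodesics starting at $y$ and pairwise forming the angle $0$. The angle is a metric on the set of directions, whose completion is CAT(1)~\cite[II.3.19]{BrHa}.

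A subset $S$ \emph{spans} a space $Z$ if any two distinct points of $Z$ lie on a geodesic with both ends in $S$. A compact CAT(0) space $Y$ is spanned by $\partial Y$: take a longest geodesic through the two points.

\subsection{Polyhedral complexes and their boundaries}
A \emph{$\kappa$-complex} is a finite complex whose cells are convex polytopes of constant curvature $\kappa$, glued by isometries of faces, and endowed with the length metric~\cite[I.7.37]{BrHa}. For $\kappa=1$ we allow disconnected complexes and truncate all distances at $\pi$. A \emph{CAT($\kappa$) complex} is a $\kappa$-complex that is a CAT($\kappa$) space. A cell is \emph{free} if it is a facet of exactly one cell, and $\partial X$ is the union of the closed free cells. This set is not affected by subdivision.

Let $x$ be a point of a CAT($\kappa$) complex $X$. After a subdivision, $X$ is simplicial and $x$ is a vertex. The directions at $x$ form the \emph{link} $L$ of $x$, which is a CAT(1) complex with $\dim L<\dim X$. For small $\delta>0$, the closed $\delta$-ball around $x$ is a cone over $L$~\cite[I.7.39, II.5.2]{BrHa}. This means that its points other than $x$ can be uniquely written as $t\xi$ with $\xi\in L$ and $0<t\le\delta$, where $d(x,t\xi)=t$ and
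\begin{equation}\label{eq-cone}
\cang_x(t\xi,s\zeta)=d(\xi,\zeta).
\end{equation}
Moreover, $t\xi\in\partial X$ if and only if $\xi\in\partial L$. The following lemma is a local form of~\cite[II.5.10]{BrHa}.

\begin{lemma}\label{lem-extension}
In a CAT($\kappa$) complex $X$, a nonconstant geodesic ending at a point $x\notin\partial X$ can be prolonged beyond $x$ as a local geodesic.
\end{lemma}

\begin{proof}
We use induction on $\dim X$. The link $L$ of $x$ has empty boundary and is not a single point. Let $\xi\in L$ be the direction of the geodesic and let $\zeta$ be a point of $L$ farthest from $\xi$. If $d(\xi,\zeta)<\pi$, then by induction $[\xi,\zeta]$ can be prolonged beyond $\zeta$, contrary to the choice of $\zeta$. Hence $d(\xi,\zeta)=\pi$, and we can continue in the direction $\zeta$.
\end{proof}

Conversely, a geodesic hitting the interior of a free cell transversally cannot be prolonged. Thus for $\kappa\le0$ the two definitions of $\partial X$ agree.

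\section{Boundary rigidity of CAT(0) polyhedral complexes}

In this section, we prove Theorem~\ref{thm-complexes} and Corollary~\ref{cor-stability}. Since the induction passes through links, we treat the three values of $\kappa$ together.

\subsection{Facts about CAT($\kappa$) spaces}
We need two consequences of the comparison inequality. The first is a form of Alexandrov's flat triangle lemma~\cite[II.2.9]{BrHa}.

\begin{lemma}[Flat Triangles]\label{lem-flat}
Let $y,a,b$ be the vertices of a triangle of perimeter less than $2D$ in a CAT($\kappa$) space, with $a,b\ne y$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\cang_y(a_1,b)=\cang_y(a,b)$ for an interior point $a_1$ of $[y,a]$, then $\angle_y(a,b)=\cang_y(a,b)$.
\item If $\angle_y(a,b)=\cang_y(a,b)<\pi$, then for all $u,v\in[a,b]$ we have $\angle_y(u,v)=\cang_y(u,v)$, and the directions of $[y,u]$ and $[y,v]$ lie on the geodesic joining those of $[y,a]$ and $[y,b]$.
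\end{enumerate}
\end{lemma}

\begin{proof}
(i) By assumption, $d(a_1,b)$ equals the corresponding distance in the comparison triangle of $y,a,b$. If for some interior point $u$ of $[y,a_1]$ the distance $d(u,b)$ were smaller than its comparison value, then the comparison inequality for the triangle $u,a,b$ would make $d(a_1,b)$ smaller too. Hence $\cang_y(u,b)=\cang_y(a,b)$ for all such $u$, and we let $u$ tend to $y$.

(ii) Suppose that $a,u,v,b$ occur in this order. Then
\begin{align*}
\angle_y(a,b)&\le\angle_y(a,u)+\angle_y(u,v)+\angle_y(v,b)\\
&\le\cang_y(a,u)+\cang_y(u,v)+\cang_y(v,b)\le\cang_y(a,b),
\end{align*}
the last inequality being Alexandrov's lemma~\cite[I.2.16]{BrHa}. So equality holds throughout.
\end{proof}

\begin{lemma}[Leaving a Ball]\label{lem-exit}
Let $Z$ be a CAT($\kappa$) space, let $o\in Z$, and suppose that $\rho=d(o,\cdot)$ is less than $D/2$ on $Z$.
\begin{enumerate}[label=\textup{(\roman*)}]
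\item If $z\ne o,w$, then $\rho(w)$ is at least the third side of the triangle of $M^2_\kappa$ in which two sides of lengths $\rho(z)$ and $d(z,w)$ form the angle $\angle_z(o,w)$. In particular, $\rho(w)>\rho(z)$ if $\angle_z(o,w)\ge\pi/2$.
\item At an interior point of a geodesic, $\rho$ is smaller than at one of the ends.
\item For all $r,\lambda\in(0,D/2)$ there is $\mu\in(0,\lambda/2)$ with the following property. Suppose that $\rho(z_0)=r$, $d(z,z_0)\le\mu$, and $z\in[w,q]$, where $w\ne z$ and $\rho(w)\le\rho(z)$. Then $[z,q]$ contains a point $a$ with $d(a,z_0)<\lambda$ such that $a=q$ or $\rho(a)>r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (i) is~\cite[II.1.7]{BrHa}. At an interior point $z\ne o$ of a geodesic, the two angles with $[z,o]$ add up to at least $\pi$, so (i) implies (ii). For (iii), choose $\mu<\min(r,\lambda/2)$ so that the right triangle of $M^2_\kappa$ with legs $r-\mu$ and $\lambda/2$ has hypotenuse longer than $r$. If $d(z,q)\le\lambda/2$, take $a=q$. Otherwise, let $a\in[z,q]$ be at distance $\lambda/2$ from $z$. By (i) we have $\angle_z(o,w)<\pi/2$. Hence $\angle_z(o,a)>\pi/2$, and (i) gives $\rho(a)>r$.
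\end{proof}

\subsection{Matched points}\label{sec-matching}
We now state the assertion to be proved by induction. Let $X$ be a CAT($\kappa$) complex, let $o\in X$, and let $0<R<D/2$. Let $B$ be the closed $R$-ball around $o$ and set
\[
S=\{p\in B:\ p\in\partial X\text{ or }d(o,p)=R\}.
\]
This set is compact, and it spans $B$ by Lemma~\ref{lem-extension}. Let $Y$ be a CAT($\kappa$) space all of whose points are within distance $R$ of a point $o'\in Y$, and let $p\mapsto p'$ be a distance-preserving map from $S$ onto a subset $S'$ of $Y$. We write $\rho$ both for $d(o,\cdot)$ on $B$ and for $d(o',\cdot)$ on $Y$. We say that $x\in B$ and $y\in Y$ \emph{match} if
\[
d(x,p)=d(y,p')\quad\text{for all }p\in S.
\]
A point of $B$ or $Y$ is \emph{matched} if it matches some point of the other space.

\begin{proposition}\label{prop-peeling}
Suppose that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $S'$ spans $Y$;
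\item $o$ and $o'$ match;
\item for some $R_0<R$, all points of $B$ and of $Y$ at which $\rho\ge R_0$ are matched.
\end{enumerate}
Then every point of $B$ and of $Y$ has a unique match, and this defines an isometry $B\to Y$.
\end{proposition}

The proof is by induction on $\dim X$, simultaneously for all $\kappa$, and it ends in Subsection~\ref{sec-reconstruction}. If $S=\varnothing$, then $B$ and $Y$ are single points. This covers the case $\dim X=0$. From now on, $S\ne\varnothing$ and (a), (b), (c) hold. Then $Y$ is a continuous image of $S\times S\times[0,1]$, so it is compact.

\begin{lemma}\label{lem-matching}
Matching defines an isometry $x\mapsto x'$ from a compact subset of $B$ onto a compact subset of $Y$. It extends the given map on $S$ and preserves $\rho$. For matched points $a,b,c\in B$, we have $b\in[a,c]$ if and only if $b'\in[a',c']$.
\end{lemma}

\begin{proof}
Since $S$ spans $B$, we have $d(x_1,x_2)=\max_{p\in S}|d(x_1,p)-d(x_2,p)|$ for all $x_1,x_2\in B$. By (a), the same formula holds in $Y$ with $S'$. Thus matches are unique and matching preserves distances. The matching pairs form a closed subset of $B\times Y$. The remaining assertions follow from (b) and the uniqueness of geodesics.
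\end{proof}

Suppose, aiming at a contradiction, that some point is not matched. Let $r$ be the supremum of $\rho$ over the unmatched points of $B$ and $Y$. By (b) and (c), we have $0<r<R$. A point with $\rho=r$ either belongs to $S$ or $S'$, or is a limit of points with $\rho>r$, as one sees by prolonging the geodesic from the basepoint. Hence
\begin{equation}\label{eq-outside}
\text{all points of $B$ and of $Y$ at which $\rho\ge r$ are matched.}
\end{equation}
By compactness, there are matching points $x_0$ and $y_0=x_0'$ with $\rho=r$, one of which is a limit of unmatched points. We will show that this is impossible.

\subsection{The link of a farthest point}
Let $L$ be the link of $x_0$ and let $L'$ be the space of directions at $y_0$. Denote by $\nu\in L$ and $\nu^*\in L'$ the directions of $[x_0,o]$ and $[y_0,o']$. Fix $\delta<\min(r,R-r)$ such that the closed $\delta$-ball around $x_0$ is a cone over $L$. In this ball, $S$ coincides with $\partial X$. We call a point $a$ of this ball \emph{outer} if $\rho(a)>r$ or $a\in\partial X$. Outer points are matched. Their matches are exactly the points within distance $\delta$ of $y_0$ that satisfy $\rho>r$ or belong to $S'$.

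Let $\Gamma$ be the set of unit speed geodesics $\gamma\colon[0,\delta]\to Y$ with $\gamma(0)=y_0$. It is compact for uniform convergence.

\begin{lemma}\label{lem-compact}
Every point within distance $\delta$ of $y_0$ lies on a member of $\Gamma$. Consequently, $L'$ is a compact CAT(1) space.
\end{lemma}

\begin{proof}
By (a), a point $y\ne y_0$ lies on some $[y_0,p']$ with $p\in S$. If $d(y_0,p')<\delta$, then $p=t\xi$ with $\xi\in\partial L$. In this case $\delta\xi\in S$, and $p'\in[y_0,(\delta\xi)']$ by Lemma~\ref{lem-matching}. This proves the first assertion. So the map sending $\gamma\in\Gamma$ to its direction is onto $L'$. It is continuous because angles are bounded by comparison angles. Thus $L'$ is compact and equals its completion.
\end{proof}

Let $A$ be the set of all $\xi\in L$ such that $t\xi$ is matched for at least two values of $t\in(0,\delta]$. It contains the direction of every outer point other than $x_0$; in particular $\partial L\subseteq A$. For $\xi\in A$, let $\xi'\in L'$ be the direction of $[y_0,(t\xi)']$, where $t\xi$ is matched. By Lemma~\ref{lem-matching}, it does not depend on $t$.

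\begin{lemma}\label{lem-angles}
The map $\xi\mapsto\xi'$ from $A$ to $L'$ preserves distances.
\end{lemma}

\begin{proof}
For $\xi,\zeta\in A$, pick matched points $a_1=t_1\xi$, $a=t\xi$, and $b=s\zeta$ with $0<t_1<t$ and $s>0$. Matching preserves comparison angles, so $\cang_{y_0}(a_1',b')=\cang_{y_0}(a',b')=d(\xi,\zeta)$ by~\eqref{eq-cone}. Since $a_1'$ is an interior point of $[y_0,a']$, Lemma~\ref{lem-flat}(i) gives $\angle_{y_0}(a',b')=d(\xi,\zeta)$.
\end{proof}

The induction is possible because $A$ contains much more than the directions in which $\rho$ increases.

\begin{lemma}\label{lem-cap}
There is $\theta_0\in(0,\pi/2)$ such that $A$ contains every $\xi\in L$ with $d(\nu,\xi)\ge\theta_0$, and every $\gamma\in\Gamma$ whose direction is at distance at least $\theta_0$ from $\nu^*$ has the form $[y_0,(\delta\xi)']$ with $\xi\in A$.
\end{lemma}

\begin{proof}
Choose $\theta_0$ so close to $\pi/2$ that for every $t\in[\delta/2,\delta]$, the triangle of $M^2_\kappa$ in which sides of lengths $r$ and $t$ form the angle $\theta_0$ has third side longer than $r$. By Lemma~\ref{lem-exit}(i) and~\eqref{eq-outside}, for $\xi$ and $\gamma$ as in the statement, the points $t\xi$ and $\gamma(t)$ are matched for all these $t$. By Lemma~\ref{lem-matching}, the matches of the points $\gamma(t)$ lie on one geodesic starting at $x_0$.
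\end{proof}

Next we study the remaining directions at $y_0$. For $\theta<\pi/2$, let $\Gamma_\theta$ be the compact set of all $\gamma\in\Gamma$ whose direction is within distance $\theta$ of $\nu^*$.

\begin{lemma}\label{lem-inward}
For every $\theta\in(0,\pi/2)$ there is $\varepsilon\in(0,\delta)$ such that the following holds for all $\gamma_1,\gamma_2\in\Gamma_\theta$, with directions $\omega_1,\omega_2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\cang_{y_0}(\gamma_1(s),\gamma_2(t))=d(\omega_1,\omega_2)$ for all $s,t\in(0,\varepsilon]$.
\item If $\omega_1\ne\omega_2$, then $\omega_1$ and $\omega_2$ lie on a geodesic of $L'$ of length less than $\pi$, each end of which belongs to $(\partial L)'$ or is at distance more than $\theta$ from $\nu^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma_\theta$, the first variation formula gives $t>0$ with $\rho(\gamma(t))<r$. This inequality persists for nearby geodesics, and by Lemma~\ref{lem-exit}(ii) it then holds on all of $(0,t]$. By compactness, there is $\lambda\in(0,\delta)$ such that
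\begin{equation}\label{eq-inward}
\rho(\gamma(t))<r\quad\text{for all }\gamma\in\Gamma_\theta\text{ and }t\in(0,\lambda].
\end{equation}
Take $\mu$ from Lemma~\ref{lem-exit}(iii), and then $\varepsilon>0$ such that $\rho(\gamma(\mu))\le r-\varepsilon$ for all $\gamma\in\Gamma_\theta$.

Let $y_i$ be the first point of $\gamma_i$ with $\rho(y_i)=r-\varepsilon$. Then $\varepsilon\le d(y_0,y_i)\le\mu$. If $y_1=y_2$, then $\gamma_1$ and $\gamma_2$ agree on $[0,\varepsilon]$ and we are done. Otherwise, take a geodesic through $y_1$ and $y_2$ with ends in $S'$. It avoids $y_0$. Indeed, between $y_1$ and $y_2$ we have $\rho<r$, and by the choice of these two points neither of them lies between $y_0$ and the other.

Since $\rho(y_1)=\rho(y_2)$, Lemma~\ref{lem-exit}(iii) applies to this geodesic in both directions. It gives outer points $a,b$ within distance $\lambda$ of $x_0$ such that $[a',b']$ is a part of the geodesic and contains $y_1$ and $y_2$. Let $\xi,\zeta\in A$ be the directions of $a$ and $b$. By Lemma~\ref{lem-angles} and~\eqref{eq-cone},
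\[
\angle_{y_0}(a',b')=d(\xi,\zeta)=\cang_{y_0}(a',b'),
\]
and this angle is less than $\pi$ because $y_0\notin[a',b']$. By Lemma~\ref{lem-flat}(ii), $\cang_{y_0}(y_1,y_2)=d(\omega_1,\omega_2)$, which implies (i) by the monotonicity of comparison angles. By the same lemma, $\omega_1,\omega_2\in[\xi',\zeta']$. Finally, either $a\in\partial X$ and $\xi\in\partial L$, or $\rho(a')>r$, in which case $d(\nu^*,\xi')>\theta$ by~\eqref{eq-inward} and Lemma~\ref{lem-compact}. The same holds for $b$ and $\zeta$. This proves (ii).
\end{proof}

\begin{lemma}\label{lem-center}
For every $\xi\in A$, we have $d(\nu,\xi)=d(\nu^*,\xi')$.
\end{lemma}

\begin{proof}
Call $\zeta\in L$ \emph{full} if $t\zeta$ is matched for all $t\in(0,\delta]$. Matching preserves $\rho$, so for full directions the equality follows from the first variation formula. The directions in $\partial L$ are full. By Lemma~\ref{lem-exit}(i) and~\eqref{eq-outside}, so is every $\zeta$ with $d(\nu,\zeta)\ge\pi/2$. For the same reason, every $\omega\in L'$ with $d(\nu^*,\omega)\ge\pi/2$ equals $\zeta'$ for a full $\zeta$. As $\xi\mapsto\xi'$ is injective, we may thus assume that $d(\nu,\xi)$ and $d(\nu^*,\xi')$ are both less than $\pi/2$.

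We first show that $d(\nu^*,\xi')\ge d(\nu,\xi)$, assuming as we may that $\xi\ne\nu$. By Lemma~\ref{lem-extension}, we can prolong $[\xi,\nu]$ beyond $\nu$ up to a point $\zeta$ which is in $\partial L$ or at distance $\pi/2$ from $\nu$ (possibly $\zeta=\nu$). The result is a geodesic, since its length is less than $\pi$. As $\zeta$ is full,
\[
d(\nu^*,\xi')\ge d(\xi',\zeta')-d(\nu^*,\zeta')=d(\xi,\zeta)-d(\nu,\zeta)=d(\nu,\xi).
\]

For the converse inequality we may assume that $\xi'\ne\nu^*$. Apply Lemma~\ref{lem-inward}(ii) to $\xi'$ and $\nu^*$, and let $\theta$ tend to $\pi/2$. By compactness, we obtain $\omega\in L'$ such that $d(\xi',\omega)=d(\xi',\nu^*)+d(\nu^*,\omega)$, and $\omega\in(\partial L)'$ or $d(\nu^*,\omega)\ge\pi/2$. Hence $\omega=\zeta'$ for a full $\zeta$, and
\[
d(\nu,\xi)\ge d(\xi,\zeta)-d(\nu,\zeta)=d(\xi',\omega)-d(\nu^*,\omega)=d(\nu^*,\xi').\qedhere
\]
\end{proof}

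\subsection{Reconstruction via peeling}\label{sec-reconstruction}
We can now identify the two links, then two small balls around $x_0$ and $y_0$, and finally show that the identified points match. Fix $\theta_1\in(\theta_0,\pi/2)$. Let $C\subseteq L$ and $C^*\subseteq L'$ be the closed balls of radius $\theta_1$ around $\nu$ and $\nu^*$. Let $E\subseteq L$ and $E^*\subseteq L'$ be the sets of points at distance at least $\theta_0$ from $\nu$ and $\nu^*$. By Lemmas~\ref{lem-angles}, \ref{lem-cap}, and~\ref{lem-center}, the map $\xi\mapsto\xi'$ restricts to an isometry from $E$ onto $E^*$.

\begin{lemma}\label{lem-link}
The map $\xi\mapsto\xi'$ extends from $A$ to a bijection $G\colon L\to L'$ which maps $C$ isometrically onto $C^*$.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{prop-peeling} to the CAT(1) complex $L$, its ball $C$, and the CAT(1) space $C^*$. This is allowed since $\dim L<\dim X$. The role of $S$ is played by
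\[
T=\{\xi\in C:\ \xi\in\partial L\text{ or }d(\nu,\xi)=\theta_1\}\subseteq A .
\]
By Lemma~\ref{lem-center} and the isometry $E\to E^*$, its image $T'$ consists of the points of $C^*$ which belong to $(\partial L)'$ or are at distance $\theta_1$ from $\nu^*$. Given two distinct points of $C^*$, take the geodesic provided by Lemma~\ref{lem-inward}(ii) with $\theta=\theta_1$. Its intersection with the convex set $C^*$ is a geodesic with ends in $T'$. This is condition (a). Condition (b) is Lemma~\ref{lem-center}. By Lemma~\ref{lem-angles}, every $\xi\in A\cap C$ matches $\xi'$ with respect to $T$, so (c) holds with $R_0=\theta_0$.

We obtain an isometry $C\to C^*$ which sends each $\xi\in A\cap C$ to $\xi'$. Together with the bijection $\xi\mapsto\xi'$ from $L\setminus C$ to $L'\setminus C^*$, it defines $G$.
\end{proof}

Take $\varepsilon$ from Lemma~\ref{lem-inward} with $\theta=\theta_1$. Let $N$ and $N^*$ be the open $\varepsilon$-balls around $x_0$ and $y_0$.

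\begin{lemma}\label{lem-local}
There is an isometry $\Phi\colon N\to N^*$ such that $\Phi(x_0)=y_0$ and $\Phi(a)=a'$ for every outer point $a\in N$.
\end{lemma}

\begin{proof}
Let $\gamma_1,\gamma_2\in\Gamma$ have directions $\omega_1,\omega_2$. We claim that
\begin{equation}\label{eq-coneY}
\cang_{y_0}(\gamma_1(s),\gamma_2(t))=d(\omega_1,\omega_2)\quad\text{for all }s,t\in(0,\varepsilon]
\end{equation}
if $\omega_1,\omega_2$ are both in $C^*$ or both in $E^*$. The first case is Lemma~\ref{lem-inward}(i). In the second case, $\gamma_i=[y_0,(\delta\xi_i)']$ with $\xi_i\in A$ by Lemma~\ref{lem-cap}. By~\eqref{eq-cone} and Lemma~\ref{lem-angles}, the equality holds for $s=t=\delta$, and hence for all smaller $s,t$.

In particular, two members of $\Gamma$ with the same direction agree on $[0,\varepsilon]$. So we can set $\Phi(x_0)=y_0$ and $\Phi(t\xi)=\gamma(t)$, where $\gamma\in\Gamma$ has direction $G(\xi)$. By Lemmas~\ref{lem-compact} and~\ref{lem-link}, $\Phi$ is a bijection from $N$ to $N^*$ sending each outer point $a$ to $a'$. By~\eqref{eq-cone} and~\eqref{eq-coneY}, it is isometric on the cone over $C$ and on the cone over $E$. Since $\theta_0<\theta_1$, the interiors of these two cones cover $N\setminus\{x_0\}$, and the interiors of their images cover $N^*\setminus\{y_0\}$. Thus $\Phi$ and $\Phi^{-1}$ preserve the length of every geodesic avoiding the center, and also of every radial geodesic. As $N$ and $N^*$ are convex, both maps are 1-Lipschitz.
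\end{proof}

It remains to compare distances to the points of $S$. This needs an argument, because the geodesics leading to these points may run through the part of $B$ that has not been identified yet.

\begin{lemma}\label{lem-global}
Every point $x$ sufficiently close to $x_0$ matches $\Phi(x)$.
\end{lemma}

\begin{proof}
Let $x\in N$, $y=\Phi(x)$, and $q\in S$. For an outer point $a\in N$, we have $d(x,a)=d(y,a')$ and $d(a,q)=d(a',q')$. By the triangle inequality,
\begin{align}
a\in[x,q]&\ \Rightarrow\ d(y,q')\le d(x,q), & a'\in[y,q']&\ \Rightarrow\ d(x,q)\le d(y,q'),\label{eq-before}\\
x\in[a,q]&\ \Rightarrow\ d(y,q')\ge d(x,q), & y\in[a',q']&\ \Rightarrow\ d(x,q)\ge d(y,q').\label{eq-after}
\end{align}
Since $S$ is compact, it suffices to fix $q_0\in S$ and to prove that $d(x,q)=d(y,q')$ for all $(x,q)$ close to $(x_0,q_0)$. If $q_0\in N$, then $q$ is an outer point of $N$ and this is clear. So let $q_0\notin N$. By Lemma~\ref{lem-matching}, $[x_0,q_0]\cap N$ contains a point with $\rho>r$ if and only if $[y_0,q_0']\cap N^*$ does.

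Suppose first that both do. By continuity, so do $[x,q]\cap N$ and $[y,q']\cap N^*$, and the two implications in~\eqref{eq-before} give the equality.

Suppose now that neither does. By Lemma~\ref{lem-exit}(ii), each of $[x_0,q_0]$ and $[y_0,q_0']$ contains a point with $\rho<r$. By continuity, $[q,x]$ contains a point $w$ with $\rho(w)<\rho(x)$. Prolong $[q,x]$ beyond $x$ up to a point of $S$. If $x$ is close enough to $x_0$, then Lemma~\ref{lem-exit}(iii) with $\lambda=\varepsilon$ gives an outer point $a\in N$ with $x\in[a,q]$. The same argument in $Y$, using (a), gives an outer point $b\in N$ with $y\in[b',q']$. Now the two implications in~\eqref{eq-after} give the equality.
\end{proof}

By Lemmas~\ref{lem-local} and~\ref{lem-global}, all points near $x_0$ and all points near $y_0$ are matched. This contradicts the choice of $x_0$ and $y_0$ in Subsection~\ref{sec-matching}. So all points are matched, and Proposition~\ref{prop-peeling} follows from Lemma~\ref{lem-matching}. We can now deduce our main result.

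\thmComplexes*

\begin{proof}
Here $\kappa\in\{0,-1\}$. We prove slightly more: a distance-preserving map $p\mapsto p'$ from $\partial X$ to a CAT($\kappa$) space $Y$ extends to a unique isometry $X\to Y$ as soon as its image spans $Y$. If $\partial X=\varnothing$, both spaces are points. Otherwise, choose $o\in\partial X$ and $R>R_0>\operatorname{diam}X$. Note that $\operatorname{diam}Y\le\operatorname{diam}X$. Then $B=X$ and $S=\partial X$, conditions (a) and (b) hold, and (c) is void. Proposition~\ref{prop-peeling} gives the extension. It is unique because any extension sends each point to its match.
\end{proof}

\corStability*

\begin{proof}
For large $j$, every point of $Y_j$ lies on a geodesic with ends in $\partial Y_j$. By convexity of the distance, moving the ends by at most $\eta$ moves the geodesic by at most $\eta$. So from an $\eta$-net of $\partial Y_j$ we obtain a $2\eta$-net of $Y_j$, and the spaces $Y_j$ are uniformly totally bounded. By Gromov's compactness theorem, every subsequence has a further subsequence along which the pairs $(Y_j,\partial Y_j)$ converge to a compact pair $(Y,S')$. The space $Y$ is CAT($\kappa$)~\cite[II.3.10]{BrHa}, the set $S'$ is isometric to $\partial X$, and $S'$ spans $Y$ because limits of geodesics are geodesics. By the statement established in the preceding proof, $Y$ is isometric to $X$.
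\end{proof}

\section{Boundary rigidity of polyhedral manifolds}

In this section, $X$ and $Y$ are as in Theorem~\ref{thm-manifolds}, and $p\mapsto p'$ is an isometry $\partial X\to\partial Y$. Being uniquely geodesic, $X$ is CAT(0)~\cite[II.5.4]{BrHa}. No comparison inequality is available in $Y$, so we argue by unfolding instead of peeling.

The two manifolds have the same dimension $n$. The case $n=1$ is trivial, so let $n\ge2$. The map $p\mapsto p'$ preserves lengths of curves. Hence it is an isometry for the intrinsic polyhedral metrics of the boundaries, it is conical near every point, and so it is piecewise linear. After subdividing, we may assume that $X$ and $Y$ are simplicial and that the map is a simplicial isomorphism, isometric on each simplex. We use it to identify the inward unit vectors of $X$ and of $Y$ based at interior points of boundary facets, sending inward normals to inward normals.

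\subsection{Chords and their companions}
Follow a unit vector of $X$ or $Y$ in a straight line, crossing the interiors of $(n-1)$-simplices, until the path reaches the boundary or the $(n-2)$-skeleton. The sequence of $n$-simplices it visits is its \emph{gallery}. A gallery can be unfolded into $\R^n$ so that the path becomes a part of a line. Since there are countably many finite galleries, almost no vector leads to the $(n-2)$-skeleton. A \emph{chord} is an oriented straight path which avoids the $(n-2)$-skeleton and meets the boundary exactly at its two ends. In $X$, straight paths are local geodesics, hence geodesics. Thus almost every unit vector of $X$ lies on a chord.

\begin{lemma}\label{lem-companion}
Let $\gamma$ be a chord of $X$ from $p$ to $q$, with initial vector $w$. Suppose that the straight path $\gamma'$ of $Y$ with initial vector $w$ does not run into the $(n-2)$-skeleton. Then $\gamma'$ is a chord and a shortest path from $p'$ to $q'$.
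\end{lemma}

\begin{proof}
For $p_1\in\partial X$ close to $p$, the segment from $p_1$ to $q$ in the unfolded gallery of $\gamma$ is again a chord. So the function $p_1\mapsto d(p_1,q)$ on $\partial X$ is smooth near $p$, and its gradient at $p$ is the tangential part of $-w$. Let $c$ be a unit speed shortest path from $p'$ to $q'$ in $Y$. Near $p'$, the space $Y$ is a Euclidean half-space and $c$ is a segment. For a small fixed $t>0$,
\[
d(p_1,q)=d(p_1',q')\le|p_1'-c(t)|+d(c(t),q'),
\]
with equality for $p_1=p$. Differentiating in $p_1$, we see that the initial vector of $c$ has the same tangential part as $w$, and therefore equals $w$. A shortest path cannot bend outside the $(n-2)$-skeleton, and it cannot continue after hitting the interior of a boundary facet transversally. Hence $c=\gamma'$.
\end{proof}

We call $\gamma'$ the \emph{companion} of $\gamma$. It has the same length as $\gamma$, and we say that $\gamma'(t)$ \emph{corresponds} to $\gamma(t)$. A unit vector of $X$ is \emph{good} if it lies on a chord that has a companion. Almost all unit vectors are good.

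\begin{lemma}\label{lem-concurrent}
For almost every $x\in X$ there is a point $F(x)\in Y$ such that almost every unit vector $v$ at $x$ is good, and $F(x)$ is the point corresponding to $x$ on the companion of the chord through $v$.
\end{lemma}

\begin{proof}
Fix an $n$-simplex $\sigma$ of $X$ and place it in $\R^n$. Let $(x,v)$ be a good vector with $x$ in the interior of $\sigma$, and let $\gamma$ be its chord. Unfold the gallery of $\gamma$ keeping $\sigma$ in place. Then unfold the gallery of $\gamma'$ so that the two initial boundary facets coincide according to the map $p\mapsto p'$, with the same inward side. Both chords become the same segment of $\R^n$. We call this pair of unfolded galleries the \emph{type} of $(x,v)$. The vectors of a given type form an open set. For each of them, the two chords end at the same point of $\R^n$, which represents some $q\in\partial X$ in one gallery and $q'$ in the other. Therefore the two terminal boundary facets also coincide according to the map $p\mapsto p'$, with the same inward side.

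There are finitely many types, because chords that are shortest paths cross a bounded number of simplices~\cite[I.7.28]{BrHa}. Let $\mathcal P$ be the finite set of affine $(n-2)$-planes spanned by the $(n-2)$-faces of the simplices occurring in the types. Almost every $x\in\sigma$ has the following properties: almost all vectors at $x$ are good; $x$ is not in the hyperplane spanned by any facet of a simplex occurring in a type; and no hyperplane contains $x$ and two distinct members of $\mathcal P$. Fix such an $x$.

For $P\in\mathcal P$, the directions of the hyperplane through $x$ and $P$ form a great sphere $C_P\subset\mathbb S^{n-1}$. These spheres are distinct, and they cut $\mathbb S^{n-1}$ into open \emph{chambers}. Each chamber contains a good vector $v$. As $v$ moves in its chamber, the line $x+\R v$ meets no member of $\mathcal P$. So it keeps crossing the same facets of the two galleries, transversally and in the same order, and $x$ keeps its place in this order. Hence all vectors of a chamber are good, have the same type, and give the same point of $Y$ corresponding to $x$.

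It remains to compare two chambers adjacent along a sphere $C_P$. Take $v$ in their common wall and on no other sphere $C_Q$. The line $x+\R v$ meets the union of $\mathcal P$ in at most one point, and this point is not $x$. So one of its two rays from $x$ avoids that union. Along this ray, the galleries in $X$ of both types consist of the simplices visited by the straight path of $X$ leaving $x$ in the direction of the ray. Thus they coincide up to and including a boundary facet. By the first paragraph, the galleries in $Y$ of both types are placed in the same way at the corresponding boundary facet of $Y$. From there back to $x$, both consist of the simplices visited by one straight path of $Y$, which avoids the $(n-2)$-skeleton. Hence the two chambers give the same point of $Y$. Any two chambers are linked by a chain of adjacent ones, and the lemma follows.
\end{proof}

\subsection{Reconstruction via chords}
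The map $F$ of Lemma~\ref{lem-concurrent} is the required isometry.

\thmManifolds*

\begin{proof}
Let $U\subset X$ be a small Euclidean ball or half-ball disjoint from the $(n-2)$-skeleton. For almost every pair $x_1,x_2\in U$, Lemma~\ref{lem-concurrent} applies to the chord through $x_1$ and $x_2$ at both points. Then $F(x_1)$ and $F(x_2)$ are the corresponding points of its companion, so $d(F(x_1),F(x_2))=d(x_1,x_2)$. Consequently, after a change on a null set, $F$ is a locally 1-Lipschitz map on the complement of the $(n-2)$-skeleton. Since companions start at corresponding boundary points, we have $F(p)=p'$ on the interiors of the boundary facets.

The $(n-2)$-skeleton does not locally separate the manifold $X$. So any polygonal path can be pushed off it with an arbitrarily small increase in length, and $F$ extends to a 1-Lipschitz map $X\to Y$ with $F(p)=p'$ on $\partial X$. Any two points of $X$ lie on a geodesic $[p,q]$ with $p,q\in\partial X$. As $d(p',q')=d(p,q)$, the map $F$ is isometric on $[p,q]$. Hence $F$ is an isometric embedding. It maps the interior of $X$ into the interior of $Y$. The image is closed there by compactness, and open by invariance of domain. Thus $F$ is onto.
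\end{proof}

\section{Final remarks}

We have shown that, for the geodesic metric, all finite CAT(0) polyhedral complexes are boundary rigid. What is recovered is the metric space and not the cell structure, since a subdivision changes no distance. Our data are also different from the finite matrix of graph distances used in~\cite{ChCh,BlChCh}, so Theorem~\ref{thm-complexes} does not formally contain the results of these papers.

The hypotheses of our theorems cannot simply be omitted. In Theorem~\ref{thm-complexes}, it is not enough to embed $\partial X$ isometrically in $Y$: the leaves of a tripod with equal legs have the same distances as the vertices of an equilateral triangle. Some assumption on $Y$, such as being CAT(0) or a manifold, is also necessary, because attaching a circle to $X$ at an interior point changes neither the combinatorial boundary nor its distances. Finally, Theorem~\ref{thm-manifolds} fails without simplicity. Remove a small square from the middle of a flat square and replace it with the walls and the top of a box of height $h$. For large $h$, no shortest path between boundary points reaches the top, so the boundary distances do not depend on $h$.

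Two questions remain. The first is whether Theorem~\ref{thm-complexes} holds when $X$ too is an arbitrary compact CAT(0) space. This would unify it with the results of~\cite{Cr,Ot,StUhVa} on nonpositively curved manifolds. Our proof needs small balls of $X$ to be exact cones, and Corollary~\ref{cor-stability} is not uniform in $X$, so it does not allow an approximation argument. The second is whether simple polyhedral manifolds are minimal fillings in the sense of Gromov~\cite{Gr}: must a polyhedral manifold with the same boundary, and boundary distances at least as large, have at least the same volume? For smooth simple manifolds this is a conjecture of Burago and Ivanov~\cite{BuIv}, and a discrete counterpart for Helly complexes is the subject of~\cite{BlChCh2}.

\begin{thebibliography}{99}

\bibitem{AdBe} K. Adiprasito and B. Benedetti, Collapsibility of CAT(0) spaces, Geom. Dedicata 206 (2020), 181--199.

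\bibitem{Am} S. Amar, A simple manifold with no convex foliation in three dimensions and above, arXiv:2611.39351, 2026.

\bibitem{BaLe} A. Bankovic and C. J. Leininger, Marked-length-spectral rigidity for flat metrics, Trans. Amer. Math. Soc. 370 (2018), 1867--1884.

\bibitem{BeCoGa} G. Besson, G. Courtois, and S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem{Bl} M. Blufstein, Helly complexes are Hellyfications of their boundaries, arXiv:2609.21067, 2026.

\bibitem{BlChCh} M. Blufstein, J. Chalopin, and V. Chepoi, Boundary rigidity of systolic and Helly complexes, arXiv:2506.13219, 2025.

\bibitem{BlChCh2} M. Blufstein, J. Chalopin, and V. Chepoi, Helly complexes are minimal fillings, arXiv:2611.33548, 2026.

\bibitem{Bo} M. Bourdon, Sur le birapport au bord des CAT($-1$)-espaces, Publ. Math. Inst. Hautes \'Etudes Sci. 83 (1996), 95--104.

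\bibitem{BrHa} M. R. Bridson and A. Haefliger, Metric Spaces of Non-Positive Curvature, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem{Bu} P. Buneman, A note on the metric properties of trees, J. Combin. Theory Ser. B 17 (1974), 48--50.

\bibitem{BuIv} D. Burago and S. Ivanov, Boundary rigidity and filling volume minimality of metrics close to a flat one, Ann. of Math. 171 (2010), 1183--1211.

\bibitem{ChCh} J. Chalopin and V. Chepoi, Boundary rigidity of finite CAT(0) cube complexes, arXiv:2310.04223, 2023.

\bibitem{CoLa} D. Constantine and J.-F. Lafont, Marked length rigidity for Fuchsian buildings, Ergodic Theory Dynam. Systems 39 (2019), 3262--3291.

\bibitem{Cr} C. B. Croke, Rigidity for surfaces of non-positive curvature, Comment. Math. Helv. 65 (1990), 150--169.

\bibitem{Gr} M. Gromov, Filling Riemannian manifolds, J. Differential Geom. 18 (1983), 1--147.

\bibitem{Ha} J. Haslegrave, Determining triangulations and quadrangulations by boundary distances, J. Combin. Theory Ser. B 163 (2023), 233--255.

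\bibitem{HaScTaTa} J. Haslegrave, A. Scott, Y. Tamitegama, and J. Tan, Boundary rigidity of 3D CAT(0) cube complexes, arXiv:2309.04385, 2023.

\bibitem{HePa} S. Hersonsky and F. Paulin, On the rigidity of discrete isometry groups of negatively curved spaces, Comment. Math. Helv. 72 (1997), 349--388.

\bibitem{IlLeSa} J. Ilmavirta, J. Lehtonen, and M. Salo, Geodesic X-ray tomography for piecewise constant functions on nontrapping manifolds, Math. Proc. Cambridge Philos. Soc. 168 (2020), 29--41.

\bibitem{Iv} S. Ivanov, On Gromov--Hausdorff stability in a boundary rigidity problem, Geom. Topol. 15 (2011), 677--697.

\bibitem{La} K. Lam, Simple manifolds need not admit strictly convex foliations, arXiv:2611.39358, 2026.

\bibitem{Mi} R. Michel, Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques, Invent. Math. 65 (1981), 71--83.

\bibitem{Ot} J.-P. Otal, Sur les longueurs des g\'eod\'esiques d'une m\'etrique \`a courbure n\'egative dans le disque, Comment. Math. Helv. 65 (1990), 334--347.

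\bibitem{PeUh} L. Pestov and G. Uhlmann, Two dimensional compact simple Riemannian manifolds are boundary distance rigid, Ann. of Math. 161 (2005), 1093--1110.

\bibitem{StUhVa} P. Stefanov, G. Uhlmann, and A. Vasy, Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge, Ann. of Math. 194 (2021), 1--95.

\bibitem{Yi} Y. Yi, Rigidity of simple Riemannian manifolds from semidefinite boundary Hessians of distance difference functions, arXiv:2612.02842, 2026.

\bibitem{Za} K. A. Zareckii, Constructing a tree on the basis of a set of distances between the hanging vertices (in Russian), Uspekhi Mat. Nauk 20 (1965), no. 6, 90--92.

\end{thebibliography}

\end{document}
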